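\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\deff}{d_{\rm eff}}
\newcommand{\mL}{\mathbf{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cI}{{\cal I}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}

\title{\bf Distributed Convex Optimization\\ Can Be as Cheap as Averaging}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Compression, error compensation and acceleration all lower the number of bits that $n$ nodes must broadcast to minimize the average of their convex functions on $\R^d$ to accuracy $\epsilon$. For general losses, however, the known guarantees grow polynomially with a condition number or with $1/\epsilon$, or else charge every node about $d^2$ bits. We show that these costs disappear when there are many nodes. We give a polynomial-time method that minimizes an average of arbitrary bounded convex functions with $\tilde O(nd+d^2)$ bits in total, where the previous bound was $\tilde O(nd^2)$. No smoothness, strong convexity or similarity of the data is assumed. For $n\ge d$ and high accuracy, this is optimal up to one logarithmic factor. If moreover $n\ge (d\log_2(2d/\epsilon))^3$, it is optimal up to a constant: the communication complexity of convex optimization is then $\Theta(nd\log(1/\epsilon))$, the same as that of averaging $n$ vectors. For smooth problems with $\ell_2$ regularization, the number of vectors sent depends on an effective dimension in place of $d$.
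\end{abstract}

\section{Introduction}

The subject of this paper is the distributed problem
\begin{equation}\label{eq:problem}
\min_{x\in X}\left[P(x):=f(x)+\psi(x)\right],\qquad f(x):=\frac1n\sum_{\tau=1}^n f^{(\tau)}(x).
\end{equation}
Here $X\subseteq\R^d$ is closed and convex with nonempty interior, and $f^{(\tau)},\psi:X\to\R$ are convex. Only node $\tau$ knows $f^{(\tau)}$, while all nodes know $X$ and $\psi$. We suppose that a minimizer $x^*$ exists and write $P^*=P(x^*)$. Our main result needs only the following normalization.

\begin{assumption}\label{as:bounded}
The set $X$ is compact, and $f^{(1)},\dots,f^{(n)},\psi$ take values in $[0,1]$.
\end{assumption}

Functions that are $G$-Lipschitz on a compact set of diameter $R$ satisfy this after shifting and scaling, with $\epsilon$ replaced by $\epsilon/(GR)$. Examples are logistic regression, support vector machines and $\ell_1$ regression, with any number of data points per node.

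We count communication in the \emph{broadcast}, or blackboard, model. Nodes write bits that everyone can read. The next speaker, the stopping time and the output are determined by the bits written so far and by shared randomness. Equivalently, there is a server and only the uplink is charged. This is the usual accounting for compressed methods, and is the one used in \cite{QRZ,ADIANA,HHY}. All maps are taken to be measurable.

For $0<\epsilon\le 1/2$, let ${\cal C}(n,d,\epsilon)$ be the least $B$ with the following property. For every $X$ and $\psi$ as in Assumption~\ref{as:bounded}, some protocol writes at most $B$ bits and, on every input satisfying that assumption, outputs $x\in X$ with $P(x)-P^*\le\epsilon$ with probability at least $2/3$. The notation $\tilde O$ hides logarithmic factors, including $\log(1/\epsilon)$.

\subsection{Compression and the condition number}

Error compensation \cite{Seide} stores the error of a compressed message and adds it to the next one. Qian, Richt\'arik and Zhang \cite{QRZ} combined it with variance reduction and momentum. Their method ECLK has a communication cost that grows like $\sqrt\kappa$ on smooth strongly convex problems with condition number $\kappa$. With independent unbiased compressors, ADIANA \cite{ADIANA,HHY} needs $\tilde O(nd+d\sqrt{n\kappa})$ bits in total. Smoothness matrices lead to finer bounds \cite{SHR,CORE}, which remain polynomial in the eigenvalues. The compressed Newton methods of \cite{IQR} have local rates that are free of $\kappa$, but their global rates depend on it.

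The natural benchmark is about $nd\log(1/\epsilon)$ bits, which is what it costs to average $n$ vectors. Alistarh and Korhonen \cite{AK} proved such a lower bound for point-to-point communication and matched it for constant $\kappa$. The correct dependence on $\kappa$ for general objectives is raised as an open question in \cite{AK,ADA}.

\subsection{Methods without a condition number}

Tsitsiklis and Luo \cite{TL} solved the two-node problem with $\tilde O(d^2)$ bits, using the center of gravity method \cite{Levin,Newman}. With $n$ nodes, each of the $\tilde O(d)$ cuts collects $n$ subgradients, so the cost is $\tilde O(nd^2)$. Ghadiri et al.\ \cite{Ghadiri} obtained $\tilde O(\sum_\tau d_\tau^2)$ bits in the broadcast model when $f^{(\tau)}$ depends on $d_\tau$ coordinates. For general functions this is again $\tilde O(nd^2)$, the best published bound that we know of.

Smaller bounds are known for structured problems \cite{VWW,Ghadiri}. In particular, least squares can be solved to high accuracy with $\tilde O(nd+d^2)$ bits, even point-to-point \cite{Ghadiri}. That protocol samples rows by leverage scores and relies on the quadratic structure.

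\subsection{Contributions}

Throughout the paper, $\Lambda:=d\log_2(2d/\epsilon)$.

\paragraph{Variance reduction without smoothness.} We introduce \emph{Variance Reduced Exponential Weights} (VREW, Algorithm~\ref{alg:vrew}). It takes $O(\Lambda)$ iterations, as the center of gravity method does, but in each iteration only one node sends a vector. In total, $O((n+d)\log(2d/\epsilon))$ vectors are sent.

\paragraph{Communication complexity.} An error compensated version of VREW, which can be run in polynomial time, gives our main result:
\begin{equation}\label{eq:main}
{\cal C}(n,d,\epsilon)=O\left(\Lambda\left[n\log\left(2+\frac{\Lambda^3}{n}\right)+d\log\Lambda\right]\right)=\tilde O(nd+d^2).
\end{equation}
Up to logarithms, this improves the previous bound by the factor $\min\{n,d\}$. Together with the lower bound for averaging, it shows that
\[
{\cal C}(n,d,\epsilon)=\Theta\left(nd\log\frac1\epsilon\right)\qquad\text{if } n\ge\Lambda^3\text{ and }\epsilon\le(10n)^{-3}.
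\]
If we require only $n\ge d$ instead of $n\ge\Lambda^3$, the two bounds differ by a factor $O(\log\Lambda)$. Thus, in the broadcast model with $n\ge d$, conditioning affects the communication complexity only through logarithms.

\paragraph{High-dimensional problems.} Let $\psi=\frac\mu2\|\cdot\|^2$, and let $f$ have smoothness matrix $\mL$. Then VREW needs $\tilde O(n+\deff)$ vectors, where $\deff=\log\det(I+\mL/\mu)$. The convergence is global, and the iterations do not use $\mL$.

\paragraph{Scope.} For $n<d$ the bound \eqref{eq:main} is $\tilde O(d^2)$, the cost of the two-node protocol of \cite{TL}. We do not prove a matching lower bound in that range. We do not treat the model in which a broadcast is charged once per recipient. Our constants are universal but very large, so the results concern complexity rather than practical speed.

\section{Local Norms and Sampling}

\subsection{Log-concave densities}

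Write $t_+=\max\{t,0\}$. A \emph{tangent} of a convex function $\phi$ at an interior point $x$ of $X$ is an affine function $a\le\phi$ with $a(x)=\phi(x)$. It is obtained from one value and one subgradient. Inequalities between functions are understood on $X$.

Affine images of log-concave random vectors are log-concave. Beyond this, the analysis uses only the following fact.

\begin{lemma}[Lemmas 5.5 and 5.7 in \cite{LV}]\label{lm:LV}
A real log-concave random variable $\xi$ with mean $0$ and variance $1$ has density at most $1$, and $\Pr[|\xi|>t]\le e^{1-t}$ for all $t\ge0$.
\end{lemma}

For $x\in\R^d$, a positive definite matrix $\Sigma$ and an affine function $u$, let
\[
\|u\|_{x,\Sigma}^2:=u(x)^2+\nabla u^\top\Sigma\,\nabla u,\qquad E_{x,\Sigma}(r):=\{z:\|\Sigma^{-1/2}(z-x)\|\le r\}.
\]

\begin{definition}
Let $\gamma=10^{-5}$. The pair $(x,\Sigma)$ \emph{fits} a probability density $p$ if
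\[
\left|\int u^2p-\|u\|_{x,\Sigma}^2\right|\le\gamma\|u\|^2_{x,\Sigma}\qquad\text{for every affine }u.
\]
\end{definition}

The mean and covariance of $p$ fit $p$ with no error. We allow an error so that they can be estimated from samples.

\begin{lemma}\label{lm:fit}
Let $(x,\Sigma)$ fit a log-concave density $p$, and let $u$ be affine.
\begin{itemize}
\item[(i)] If $u(x)\ge0$, then $\int u_+\,p\ge\frac1{10}\|u\|_{x,\Sigma}$. Consequently, the support of $p$ contains $E_{x,\Sigma}(\frac1{10})$.
\item[(ii)] If $u(x)=0$, $\|u\|_{x,\Sigma}\le\frac1{10}$, and $h\ge0$ is square integrable under $p$, then
\[
\log\int e^{-u-h}p\le-\int hp+\int h^2p+\gamma\|u\|_{x,\Sigma}+8(1+\gamma)\|u\|_{x,\Sigma}^2 .
\]
\item[(iii)] For $N\ge3$ we have $|u|\le2N\|u\|_{x,\Sigma}$ on $E_{x,\Sigma}(N)$. The mass of $p$ outside this ellipsoid is at most $5^de^{1-N/3}$.
\end{itemize}
\end{lemma}

\subsection{Choosing the node that speaks}

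We sample nodes by importance. The weights are rounded so that they can be announced with about one bit per node.

\begin{definition}
Let node $\tau$ hold a number $s_\tau\ge0$, and let $\underline\sigma>0$ be public. Then ${\rm Poll}(s;\underline\sigma)$ is the following pair $(\sigma,\pi)$. The scale $\sigma$ is the smallest of $\underline\sigma,2\underline\sigma,4\underline\sigma,\dots$ with $\sum_\tau\lfloor s_\tau/\sigma\rfloor\le n$. The probabilities $\pi_\tau$ are proportional to $1+\lfloor s_\tau/\sigma\rfloor$.
\end{definition}

\begin{lemma}\label{lm:poll}
Let $\bar s=\frac1n\sum_\tau s_\tau$ and $\lambda=\log_2\max\{1,\bar s/\underline\sigma\}$.
\begin{itemize}
\item[(i)] We have $s_\tau/(n\pi_\tau)\le2\sigma$ for every $\tau$, and $\bar s\le2\sigma$.
\item[(ii)] If $\sigma>\underline\sigma$, then $\bar s>\sigma/2$.
\item[(iii)] The nodes can compute $(\sigma,\pi)$ exactly with $O(n\log(2+\lambda/n))$ bits in expectation.
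\end{itemize}
\end{lemma}

\subsection{Further assumptions}

The next assumption replaces Assumption~\ref{as:bounded} in the result on effective dimension. It is not needed for \eqref{eq:main}.

\begin{assumption}\label{as:ridge}
We have $X=\R^d$ and $\psi(x)=\frac\mu2\|x\|^2$ with $\mu>0$. The function $f$ is differentiable, and for some positive semidefinite $\mL$,
\[
f(x^*+\xi)\le f(x^*)+\langle\nabla f(x^*),\xi\rangle+\tfrac12\xi^\top\mL\xi\qquad\text{for all }\xi\in\R^d.
\]
We set $\deff:=\log\det(I+\mL/\mu)$.
\end{assumption}

For logistic regression, $\mL$ can be taken to be a quarter of the second moment matrix of the pooled data. We always have $\deff\le\min\{\tr(\mL)/\mu,\ d\log(1+\|\mL\|/\mu)\}$.

\section{Variance Reduced Exponential Weights}

\subsection{Description of the method}

The nodes share a log-concave density $p^t$ and evaluate their functions at its center $x^t$. Node $\tau$ also keeps an affine minorant $m_\tau$ of $f^{(\tau)}$, which is renewed once per epoch. It serves as the control variate. In each iteration, one sampled node sends the difference $u_\tau^t$ between its current tangent and its minorant. The density is then multiplied by $e^{-\ell^t}$, where the convex loss $\ell^t$ is given in line~\ref{ln:loss} of Algorithm~\ref{alg:vrew}.

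The affine part of $\ell^t$ is a variance reduced gradient step. The term that does the work usually done by smoothness is the hinge $(\hat u^t)_+$. It has two properties:
\[
\int(u^t_\tau)_+\,p^t\ge\tfrac1{10}\|u_\tau^t\|_{x^t,\Sigma_t},\qquad (u^t_\tau)_+\le f^{(\tau)}-m_\tau .
\]
By the first, the hinge removes mass at first order in the size of the sampling noise, while the noise itself costs only a second order term. By the second, its cost near $x^*$ is at most the error of the minorant. This error is paid for by the gradient steps of the preceding epoch, because $m_\tau$ is the average of the tangents used there. The other hinge, $(y^t-2\sigma_t)_+$, makes progress when the public part of the gradient is much larger than the noise.

Several ingredients are borrowed. Continuous exponential weights and their analysis by relative entropy are standard \cite{HEK}, and Gaussian comparators are known to give log-determinants \cite{KN}. Control variates with periodic full communication come from SVRG \cite{SVRG}. Doubling epochs appear in \cite{AY}, stored minorants in \cite{Mairal}, and importance sampling in \cite{ZZ}. To our knowledge, the hinge terms and the way they are paid for are new.

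\begin{algorithm}[t]
\caption{Variance Reduced Exponential Weights (VREW)}\label{alg:vrew}
\begin{algorithmic}[1]
\State {\bf Parameters:} number of epochs $K$; weights $W_k=2^kW_0$ with $W_0>0$; $\eta=10^{-6}$
\State {\bf Initialization:} log-concave density $p^1$ on $X$; affine $m^0_\tau\le f^{(\tau)}$; $v^0=\frac1n\sum_\tau\nabla m^0_\tau$; $t=1$
\For{$k=1,\dots,K$}
\State $r=W_k$, \ $\cI_k=\emptyset$
\While{$r>0$}
\State Take a common pair $(x^t,\Sigma_t)$ that fits $p^t$, and write $\|\cdot\|_t=\|\cdot\|_{x^t,\Sigma_t}$
\State Take a common tangent $b^t$ of $\psi$ at $x^t$, and let $y^t(z)=\langle v^{k-1}+\nabla b^t,z-x^t\rangle$
\State Node $\tau$ takes a tangent $a^t_\tau$ of $f^{(\tau)}$ at $x^t$, and sets $u^t_\tau=a_\tau^t-m_\tau^{k-1}$, \ $s^t_\tau=\|u^t_\tau\|_t$
\State $(\sigma_t,\pi^t)={\rm Poll}\big(s^t;\ \max\{\|y^t\|_t/32,\ \eta/W_k\}\big)$
\State $\alpha_t=\min\{\eta/\sigma_t,\ r\}$
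\State Draw $i_t\sim\pi^t$; node $i_t$ broadcasts $\hat u^t=u^t_{i_t}/(n\pi^t_{i_t})$ \label{ln:send}
\State $\ell^t=\alpha_t\left[y^t+\hat u^t-\hat u^t(x^t)+\frac12(\hat u^t)_++(y^t-2\sigma_t)_+\right]$ \label{ln:loss}
\State $p^{t+1}=p^te^{-\ell^t}/Z_t$, where $Z_t=\int e^{-\ell^t}p^t$ \label{ln:update}
\State Add $t$ to $\cI_k$; \ $r\leftarrow r-\alpha_t$; \ $t\leftarrow t+1$
\EndWhile
\State $w^k=\frac1{W_k}\sum_{j\in\cI_k}\alpha_jx^j$; \ node $\tau$ sets $m^k_\tau=\frac1{W_k}\sum_{j\in\cI_k}\alpha_ja^j_\tau$
\State Every node broadcasts $\nabla m^k_\tau$; \ $v^k=\frac1n\sum_\tau\nabla m^k_\tau$ \label{ln:refresh}
\EndFor
\State {\bf Output:} $w^K$
\end{algorithmic}
\end{algorithm}

\subsection{Convergence analysis: preliminaries}

Let $a^t$, $m^k$ and $\bar s^t$ denote the averages of $a^t_\tau$, $m^k_\tau$ and $s_\tau^t$ over the nodes. Let $T_k=|\cI_k|$, $T=\sum_kT_k$ and $c=\eta/72$. The stepsizes of epoch $k$ sum to $W_k$, so $m^k_\tau\le f^{(\tau)}$. Every $p^t$ is log-concave, and $x^t$ is an interior point of $X$ by Lemma~\ref{lm:fit}(i).

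We write $\E_t$ for the expectation over $i_t$, given everything that precedes this draw. Let $\chi_t=1$ if iteration $t$ ends its epoch, and $\chi_t=0$ otherwise. Both $\alpha_t$ and $\chi_t$ are known before the draw.

The first two lemmas concern one iteration $t\in\cI_k$. They hold for any log-concave $p^t$ on $X$ and any vector $v^{k-1}$. We put $e^{k-1}:=\nabla m^{k-1}-v^{k-1}$. This error is zero in Algorithm~\ref{alg:vrew}, but will be nonzero in Section~\ref{sec:cost}.

\begin{lemma}\label{lm:mass}
We have $0<Z_t<\infty$ and $\E_t[\log Z_t]\le-c+\chi_t$.
\end{lemma}

\begin{lemma}\label{lm:loss}
For every $z\in X$,
\begin{align*}
\frac{\E_t[\ell^t(z)]}{\alpha_t}\le{}&-(P(x^t)-P^*)-(f-a^t)(z)+\tfrac12(f-m^{k-1})(z)\\
&+2\big(f(z)+b^t(z)-P^*\big)_++2|\langle e^{k-1},z-x^t\rangle| .
\end{align*}
\end{lemma}

We sum these inequalities over an epoch. For a density $q$ on $X$, let $\KL(q\|p)=\int q\log(q/p)$. Let $\omega(q)$ be the supremum of $\int(f+b-P^*)_+\,q$ over all tangents $b$ of $\psi$.

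\begin{lemma}\label{lm:epoch}
Condition on the history before epoch $k$ of Algorithm~\ref{alg:vrew}. Let $p^{\rm in}$ and $p^{\rm out}$ be the densities at the start and at the end of the epoch. Let $q$ be a density with a finite first moment such that $\int|f|q$, $\omega(q)$ and $\KL(q\|p^{\rm in})$ are finite. Then the epoch ends almost surely, and
\begin{multline*}
\E\left[\KL(q\|p^{\rm out})+W_k(P(w^k)-P^*)+W_k\int(f-m^k)q+cT_k\right]\\
\le\KL(q\|p^{\rm in})+W_{k-1}\int(f-m^{k-1})q+2W_k\,\omega(q)+1 .
\end{multline*}
\end{lemma}

\subsection{Convergence analysis: main results}

Taking $q$ to be uniform on a small copy of $X$ around $x^*$ gives the result for general convex functions.

\begin{theorem}\label{th:general}
Let Assumption~\ref{as:bounded} hold. Run Algorithm~\ref{alg:vrew} with $p^1$ uniform on $X$, $m^0_\tau=0$ and $W_0=1$. Then
\[
\E[P(w^K)-P^*]\le\frac{11dK}{2^K},\qquad\E[T]\le\frac{11dK}{c}.
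\]
\end{theorem}

With Gaussian densities, the effective dimension takes the place of $d$.

\begin{theorem}\label{th:ridge}
Let Assumption~\ref{as:ridge} hold, and let $w^0\ne x^*$. Run Algorithm~\ref{alg:vrew} with $m^0_\tau$ a tangent of $f^{(\tau)}$ at $w^0$ and with $W_0=2\mu/\|\nabla P(w^0)\|^2$. At the start of each epoch $k$, reset the density to ${\cal N}\big(w^{k-1},(\mu W_{k-1})^{-1}I\big)$. Then
\[
\E[P(w^K)-P^*]\le\frac{4(1+\deff)K}{2^KW_0},\qquad\E[T]\le\frac{4(1+\deff)K}{c}.
\]
\end{theorem}

A run broadcasts at most $n(K+1)+T$ vectors of length at most $d+1$. Besides these, it is enough for each node to send the scalar $s^t_\tau$ in each iteration. The two theorems therefore have the following consequence.

\begin{corollary}
(i) Under Assumption~\ref{as:bounded}, VREW reaches expected error $\epsilon$ with $O((n+d)\log(2d/\epsilon))$ vectors in expectation.

(ii) Under Assumption~\ref{as:ridge}, it reaches expected error $\epsilon\|\nabla P(w^0)\|^2/(2\mu)$ with
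\[
O\left((n+\deff)\log\frac{2+\deff}{\epsilon}\right)
\]
vectors in expectation.
\end{corollary}

\section{Communication Cost}\label{sec:cost}

\paragraph{Error compensation.} Sending every number with $\log(1/\epsilon)$ bits would multiply the cost by that factor. To reach the optimal bound, a node must spend only $O(1)$ bits per coordinate in each epoch. We achieve this by compressing the change of $\nabla m_\tau$ in a metric that the method has learned, and compensating the error.

Let $K$ be the smallest positive integer with $2^K\epsilon\ge160dK$, and let $N=3\cdot10^{10}dK$. Both $dK$ and $N$ are $\Theta(\Lambda)$. \emph{Error Compensated Exponential Weights} (ECEW) is Algorithm~\ref{alg:vrew}, initialized as in Theorem~\ref{th:general}, with four changes.
\begin{enumerate}
\item If the $K$ epochs are not complete after $N$ iterations, stop and output $x^1$.
\item In line~\ref{ln:send}, round each entry of $(\hat u^t(x^t),\Sigma_t^{1/2}\nabla\hat u^t)\in\R^{d+1}$ to the nearest multiple of $\sigma_t/N^2$, and send the result. It describes an affine function $\tilde u^t$. Let $\tilde\ell^t$ be the loss of line~\ref{ln:loss} with $\tilde u^t$ in place of $\hat u^t$.
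\item In line~\ref{ln:update}, let $p^{t+1}$ be proportional to $p^te^{-\tilde\ell^t}\one_{E_t}$, where $E_t=E_{x^t,\Sigma_t}(N)$. A similar truncation defines the focus region in \cite{BLE}.
\item In line~\ref{ln:refresh}, use the compressor
\[
Q_k(g)=\Delta_kA_k^{1/2}\,{\rm Round}\left(\frac{A_k^{-1/2}g}{\Delta_k}\right),\quad A_k=\sum_{t\in\cI_1\cup\dots\cup\cI_k}\Sigma_t^{-1},\quad\Delta_k=\frac{\sqrt{nd}}{W_kN^{3/2}} .
\]
Here Round sends each coordinate to its floor or its ceiling, without bias and independently across coordinates and nodes. Starting from $e^0_\tau=0$, node $\tau$ computes
\[
g^k_\tau=\nabla m^k_\tau-\nabla m^{k-1}_\tau,\qquad\tilde g^k_\tau=Q_k(g^k_\tau+e^{k-1}_\tau),\qquad e^k_\tau=e^{k-1}_\tau+g^k_\tau-\tilde g^k_\tau .
\]
It broadcasts the $d$ integers that describe $\tilde g^k_\tau$. All nodes set $v^k=v^{k-1}+\frac1n\sum_\tau\tilde g^k_\tau$.
\end{enumerate}

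\begin{theorem}\label{th:bits}
Under Assumption~\ref{as:bounded}, ECEW outputs a point $x$ with $P(x)-P^*\le\epsilon$ with probability at least $9/10$. Each node computes $O(\Lambda)$ tangents, and the expected total number of bits is
\[
O\left(\Lambda\left[n\log\left(2+\frac{\Lambda^3}{n}\right)+d\log\Lambda\right]\right).
\]
Consequently, \eqref{eq:main} holds.

Suppose in addition that $X$ is given by a membership oracle, together with inner and outer balls whose radii have ratio polynomial in $d$. Then ECEW can be run with a number of oracle calls and operations on real numbers that is polynomial in $n$ and $\Lambda$, at an extra failure probability of $1/100$.
\end{theorem}

\paragraph{Optimality.} The lower bound comes from averaging. It is a version for the broadcast model of the bounds in \cite{TL,AK}, and we include its short proof for completeness.

\begin{theorem}\label{th:lower}
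We have ${\cal C}(n,d,\epsilon)\ge\frac{nd}2\log_2\frac1{40n^2\epsilon}$. This holds already for $X=[0,1]^d$, $\psi=0$ and $f^{(\tau)}(x)=\|x-\beta_\tau\|^2/d$ with $\beta_\tau\in X$.
\end{theorem}

\begin{corollary}\label{co:tight}
Let $n\ge d$ and $\epsilon\le(10n)^{-3}$. Then
\[
\frac{nd}{6}\log_2\frac1\epsilon\ \le\ {\cal C}(n,d,\epsilon)\ \le\ O\left(nd\log\frac1\epsilon\cdot\log\Lambda\right).
\]
If also $n\ge\Lambda^3$, then ${\cal C}(n,d,\epsilon)=\Theta(nd\log(1/\epsilon))$.
\end{corollary}

\paragraph{Comparison to accelerated methods.} On average, a node sends $\tilde O(d+d^2/n)$ bits in ECEW. For ADIANA the corresponding figure is $\tilde O(d+d\sqrt{\kappa/n})$, and the bound for ECLK also grows like $\sqrt\kappa$. Up to logarithms, ECEW is never worse than ADIANA when $n\ge d$, and it is better when $\kappa\gg\max\{n,d^2/n\}$. It also covers nonsmooth losses, for which $\kappa$ is infinite.

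\clearpage
\appendix
\part*{Appendix}

\section{Lemmas}

Integers are sent with a prefix code that uses $O(\log(2+|j|))$ bits for the integer $j$. By concavity of the logarithm,
\begin{equation}\label{eq:code}
M\text{ integers with mean absolute value at most }H\text{ cost }O(M\log(2+H))\text{ bits.}
\end{equation}

\subsection{Proof of Lemma~\ref{lm:fit}}

Write $\|u\|$ for $\|u\|_{x,\Sigma}$. Consider the symmetric bilinear form $\int uu'p$ on affine functions. It differs from the inner product associated with $\|\cdot\|$ by a form of operator norm at most $\gamma$. Taking $u'=1$ gives $|\int up-u(x)|\le\gamma\|u\|$. For $z\sim p$ we can therefore write $u(z)=\beta+s\xi$, where $\xi$ is as in Lemma~\ref{lm:LV}, $s\ge0$, and
\[
|\beta-u(x)|\le\gamma\|u\|,\qquad(1-\gamma)\|u\|^2\le\beta^2+s^2\le(1+\gamma)\|u\|^2 .
\]

(i) The density bound gives $\E|\xi|\ge\int_0^{1/2}(1-2t)\,dt=\frac14$, so $\E\xi_+\ge\frac18$. We may assume $\|u\|=1$. Let $J=\int u_+p$. Since $\beta\ge-\gamma$, we have $J\ge\beta_+\ge|\beta|-\gamma$ and $J\ge s/8-\gamma$. Hence
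\[
1-\gamma\le|\beta|+s\le9(J+\gamma),
\]
and $J\ge\frac1{10}$.

For a unit vector $\nu$, apply this to $u_\nu(z)=\langle\nu,\Sigma^{-1/2}(z-x)\rangle$, which has norm $1$. The supremum of $u_\nu$ over the support of $p$ is then at least $\frac1{10}$. The support is closed and convex, so it contains $E_{x,\Sigma}(\frac1{10})$.

(ii) The tail bound gives $\E|\xi|^j\le e\cdot j!$. For $|\lambda|\le\frac14$ it follows that
\[
\E e^{\lambda\xi}\le1+\frac{e\lambda^2}{1-|\lambda|}\le1+4\lambda^2 .
\]
We have $2s\le\frac14$ and $e^{-2h}\le1-2h+2h^2$. By the Cauchy--Schwarz inequality,
\[
\log\int e^{-u-h}p\le-\beta+\tfrac12\log\E e^{-2s\xi}+\tfrac12\log\int e^{-2h}p\le|\beta|+8s^2-\int hp+\int h^2p .
\]
The bounds on $\beta$ and $s$ give the claim.

(iii) The value $u(z)$ is the inner product of $(u(x),\Sigma^{1/2}\nabla u)$ with $(1,\Sigma^{-1/2}(z-x))$. This proves the first claim.

For the second, take a $\frac12$-net of the unit sphere with at most $5^d$ points. If $z\notin E_{x,\Sigma}(N)$, then $u_\nu(z)>N/2$ for some $\nu$ in the net. For $u_\nu$ we have $|\beta|\le\gamma$ and $s\le1+\gamma$, so this requires $\xi>N/3$. Apply Lemma~\ref{lm:LV} and a union bound. \qed

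\subsection{Proof of Lemma~\ref{lm:poll}}

(i) Let $c_\tau=1+\lfloor s_\tau/\sigma\rfloor$. Then $s_\tau\le c_\tau\sigma$ and $\sum_\tau c_\tau\le2n$. Both inequalities follow.

(ii) Since $\sigma/2$ was rejected, $\sum_\tau2s_\tau/\sigma>n$.

(iii) Write $\sigma=2^{j^*}\underline\sigma$. Parts (i) and (ii) give $|j^*-\lambda|\le1$.

To \emph{test} an integer $j\ge0$, the nodes write $\lfloor s_\tau/(2^j\underline\sigma)\rfloor$ in unary, one after another, and stop as soon as $n+1$ ones have appeared. A test costs at most $2n+1$ bits and decides whether $j\ge j^*$. The test of $j^*$ reveals $\pi$.

We find a starting value with exponential random variables, as in \cite{Cohen}. Node $\tau$ draws a standard exponential variable $\zeta_\tau$, independently of the other nodes, and computes
\[
j_\tau=\left\lceil\log_2\max\left\{1,\frac{s_\tau}{n\underline\sigma\zeta_\tau}\right\}\right\rceil .
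\]
The variable $\max_\tau s_\tau/(n\zeta_\tau)$ has the law of $\bar s/\zeta$ for a standard exponential $\zeta$. Hence $\hat\jmath=\max_\tau j_\tau$ satisfies
\[
\E|\hat\jmath-\lambda|\le1+\E|\log_2\zeta|=O(1).
\]
To compute $\hat\jmath$, each node in turn announces by how much it raises the running maximum. These $n$ nonnegative integers sum to $\hat\jmath$. By \eqref{eq:code} and Jensen's inequality, they cost $O(n\log(2+\lambda/n))$ bits in expectation.

Walking from $\hat\jmath$ in unit steps finds $j^*$ after at most $|\hat\jmath-j^*|+2$ tests. The expected number of tests is $O(1)$. \qed

\section{Proofs of Lemmas~\ref{lm:mass}, \ref{lm:loss} and \ref{lm:epoch}}

In the first two proofs we omit the index $t$, and write $m=m^{k-1}$.

\subsection{Proof of Lemma~\ref{lm:mass}}

All norms in this proof are $\|\cdot\|_t$. We have $\|y\|\le32\sigma$ and $\alpha\sigma\le\eta$ by construction, and $\|\hat u\|\le2\sigma$ by Lemma~\ref{lm:poll}(i). Split $\ell=\varphi+h$, where
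\[
\varphi=\alpha\,[y+\hat u-\hat u(x)],\qquad h=\alpha\left[\tfrac12\hat u_++(y-2\sigma)_+\right].
\]
The function $\varphi$ is affine, with $\varphi(x)=0$ and $\|\varphi\|\le34\eta$. Also $0\le h\le\alpha(\frac12|\hat u|+|y|)$, so $\int h^2p\le(1+\gamma)(33\eta)^2$. Lemma~\ref{lm:fit}(ii) gives
\begin{equation}\label{eq:Z}
\log Z\le-\int hp+34\gamma\eta+(1+\gamma)(33^2+8\cdot34^2)\eta^2\le-\int hp+\frac\eta{90}.
\end{equation}
In particular $Z$ is finite, and it is clearly positive. If $\chi=1$, the lemma follows.

Now let $\chi=0$. Then $\alpha=\eta/\sigma<W_k$, so $\sigma>\eta/W_k$. Let $\underline\sigma$ be the second argument passed to Poll.
\begin{itemize}
\item {\bf Case 1: $\sigma>\underline\sigma$.} Then $\bar s>\sigma/2$ by Lemma~\ref{lm:poll}(ii). We have $u_\tau(x)=f^{(\tau)}(x)-m_\tau(x)\ge0$ for every $\tau$. By Lemma~\ref{lm:fit}(i),
\[
\E_t\int hp\ge\frac\alpha{2n}\sum_\tau\int(u_\tau)_+\,p\ge\frac{\alpha\bar s}{20}\ge\frac\eta{40}.
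\]
\item {\bf Case 2: $\sigma=\underline\sigma$.} Then $\|y\|=32\sigma$. Since $y(x)=0$, Lemma~\ref{lm:fit}(i) gives
\[
\int hp\ge\alpha\left(\int y_+p-2\sigma\right)\ge\alpha(3.2-2)\sigma\ge\eta .
\]
\end{itemize}
In both cases \eqref{eq:Z} yields $\E_t\log Z\le-\frac\eta{40}+\frac\eta{90}=-c$. \qed

\subsection{Proof of Lemma~\ref{lm:loss}}

Let $\rho=\langle e^{k-1},z-x\rangle$. By the definition of $y$,
\begin{equation}\label{eq:y}
y(z)=m(z)-m(x)+b(z)-\psi(x)-\rho .
\end{equation}
We have $\E_t\hat u=a-m$ and $a(x)=f(x)$. So the affine part of the loss satisfies
\begin{align*}
\E_t[y(z)+\hat u(z)-\hat u(x)]&=a(z)+b(z)-P(x)-\rho\\
&=-(P(x)-P^*)-(f-a)(z)+(f(z)+b(z)-P^*)-\rho .
\end{align*}

For the first hinge, note that $u_\tau(z)\le f^{(\tau)}(z)-m_\tau(z)$, and that the right side is nonnegative. Hence
\[
\E_t\left[\tfrac12\hat u(z)_+\right]=\frac1{2n}\sum_\tau u_\tau(z)_+\le\tfrac12(f-m)(z).
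\]

For the second hinge, Lemma~\ref{lm:poll}(i) gives $2\sigma\ge\bar s\ge\frac1n\sum_\tau u_\tau(x)=f(x)-m(x)$. With \eqref{eq:y}, $m\le f$ and $P(x)\ge P^*$, we get
\[
y(z)-2\sigma\le m(z)+b(z)-P(x)-\rho\le f(z)+b(z)-P^*+|\rho| .
\]
Therefore $(y(z)-2\sigma)_+\le(f(z)+b(z)-P^*)_++|\rho|$. Adding the three estimates proves the lemma. \qed

\subsection{Proof of Lemma~\ref{lm:epoch}}

The update rule gives $\KL(q\|p^{t+1})=\KL(q\|p^t)+\int\ell^tq+\log Z_t$. By Lemmas~\ref{lm:mass} and~\ref{lm:loss}, with $e^{k-1}=0$,
\[
\E_t[\KL(q\|p^{t+1})]+D_t\le\KL(q\|p^t)+C_t,
\]
where
\begin{align*}
D_t&=c+\alpha_t(P(x^t)-P^*)+\alpha_t\int(f-a^t)q,\\
C_t&=\chi_t+\frac{\alpha_t}2\int(f-m^{k-1})q+2\alpha_t\omega(q).
\end{align*}
All these terms are nonnegative. Along every run, the sum of $C_t$ over the epoch is at most
\[
C:=1+W_{k-1}\int(f-m^{k-1})q+2W_k\omega(q).
\]

Sum over the first $\min\{T_k,J\}$ iterations of the epoch, and let $p_J$ be the density reached after them. This gives
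\[
\E\left[\KL(q\|p_J)+\sum D_t\right]\le\KL(q\|p^{\rm in})+C .
\]
Since $D_t\ge c$, the expectation of $\min\{T_k,J\}$ is bounded uniformly in $J$. So $T_k<\infty$ almost surely. By Fatou's lemma, the inequality also holds for the whole epoch.

Finally, $\sum_{t\in\cI_k}\alpha_t(f-a^t)=W_k(f-m^k)$ by the definition of $m^k$, and $\sum_{t\in\cI_k}\alpha_tP(x^t)\ge W_kP(w^k)$ by convexity. \qed

\section{Proof of Theorem~\ref{th:general}}

Let $q$ be uniform on $x^*+2^{-K}(X-x^*)\subseteq X$. Since $P$ is convex with values in $[0,2]$,
\begin{equation}\label{eq:q}
\log\frac{q}{p^1}=dK\log2\quad\text{and}\quad P-P^*\le2^{1-K}\qquad\text{on the support of }q .
\end{equation}
Tangents of $\psi$ lie below $\psi$, so $\omega(q)\le2^{1-K}$.

Add the inequalities of Lemma~\ref{lm:epoch} for $k=1,\dots,K$. The relative entropies telescope, and so do the terms $W_k\int(f-m^k)q$. We have $W_0\int(f-m^0)q\le1$ and $\sum_kW_k\le2^{K+1}$. Dropping nonnegative terms on the left gives
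\[
\E\left[2^K(P(w^K)-P^*)+cT\right]\le dK\log2+1+8+K\le11dK .
\]
Both claims follow. \qed

\section{Proof of Theorem~\ref{th:ridge}}

We use the Lyapunov function
\[
\Psi^k=W_k\left[P(w^k)-P^*+(f-m^k)(x^*)\right].
\]
Since $m^0$ is the tangent of $f$ at $w^0$,
\[
\frac{\Psi^0}{W_0}=\langle\nabla P(w^0),w^0-x^*\rangle-\frac\mu2\|w^0-x^*\|^2\le\frac{\|\nabla P(w^0)\|^2}{2\mu}.
\]
Thus $\Psi^0\le1$.

Fix $k$, condition on the history before epoch $k$, and write $W=W_{k-1}$. Take
\[
q={\cal N}(x^*,S),\qquad S=(\mu W)^{-1}(I+\mL/\mu)^{-1}.
\]
Since $\lambda/(1+\lambda)\le\log(1+\lambda)$ for $\lambda\ge0$, we have $W\tr(\mL S)\le\deff$. We bound the three terms on the right side of Lemma~\ref{lm:epoch}.

First, we use the formula for the relative entropy of two Gaussians, the inequality $\tr(\mu WS)\le d$, and the $\mu$-strong convexity of $P$:
\[
\KL(q\|p^{\rm in})\le\frac{\mu W}2\|w^{k-1}-x^*\|^2+\frac{\deff}2\le W(P(w^{k-1})-P^*)+\frac{\deff}2 .
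\]

Second, $m^{k-1}$ is affine and $q$ has mean $x^*$. So Assumption~\ref{as:ridge} gives
\[
W\int(f-m^{k-1})q\le W(f-m^{k-1})(x^*)+\frac{\deff}2 .
\]

Third, let $b$ be the tangent of $\psi$ at $x^*+r\nu$, where $\|\nu\|=1$ and $r\ge0$. Then
\[
b(x^*+\xi)=\psi(x^*)+\mu\langle x^*,\xi\rangle+\mu r\langle\nu,\xi\rangle-\frac\mu2r^2\le\psi(x^*)+\mu\langle x^*,\xi\rangle+\frac\mu2\langle\nu,\xi\rangle^2 .
\]
Because $\nabla f(x^*)=-\mu x^*$, it follows that
\[
(f+b)(x^*+\xi)-P^*\le\tfrac12\xi^\top\mL\xi+\tfrac\mu2\langle\nu,\xi\rangle^2 .
\]
The right side is nonnegative, and its mean for $\xi\sim{\cal N}(0,S)$ is at most $(\deff+1)/(2W)$. Hence $2W_k\omega(q)\le2(\deff+1)$.

On the left side of Lemma~\ref{lm:epoch}, we drop the relative entropy and use Jensen's inequality $\int(f-m^k)q\ge(f-m^k)(x^*)$. Altogether,
\[
\E[\Psi^k+cT_k]\le\E[\Psi^{k-1}]+3(1+\deff).
\]
Summing over $k$ gives $\E[\Psi^K+cT]\le4(1+\deff)K$. Both claims follow, since $m^K\le f$. \qed

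\section{Proof of Theorem~\ref{th:bits}}

Let $T\le N$ be the number of iterations performed. The density $p^t$ is log-concave and positive on its support
\[
X_t:=X\cap E_1\cap\dots\cap E_{t-1}.
\]
By Lemma~\ref{lm:fit}(i), $x^t\in X_t$. We keep the notation $\ell^t$ for the loss without rounding, and $Z_t=\int e^{-\ell^t}p^t$. Lemmas~\ref{lm:mass} and~\ref{lm:loss} apply to these quantities.

\subsection{The compression errors}

Rounding gives $\|\tilde u^t-\hat u^t\|_t\le\sqrt{d+1}\,\sigma_t/(2N^2)$. By Lemma~\ref{lm:fit}(iii), $|\tilde u^t-\hat u^t|\le\sigma_t/1000$ on $E_t$. Therefore
\begin{equation}\label{eq:round}
|\tilde\ell^t-\ell^t|\le\frac52\cdot\frac{\alpha_t\sigma_t}{1000}\le\frac c4\qquad\text{on }E_t .
\end{equation}

By induction on $k$, the error $e^k=\nabla m^k-v^k$ equals $\frac1n\sum_\tau e^k_\tau$. Condition on everything that precedes the rounding at the end of epoch $k$. The $nd$ coordinates of the vectors $A_k^{-1/2}e^k_\tau$ are then independent and have mean zero. Each has absolute value at most $\Delta_k$ and variance at most $\Delta_k^2/4$. Hence
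\begin{equation}\label{eq:e}
\|A_k^{-1/2}e^k_\tau\|\le\sqrt d\,\Delta_k,\qquad\E\|A_k^{-1/2}e^k\|\le\frac{\Delta_k}2\sqrt{\frac dn}=\frac d{2W_kN^{3/2}} .
\end{equation}

Let $t\in\cI_{k+1}$ and $z\in X_t$. Both $z$ and $x^t$ lie in $E_j$ for every iteration $j$ of the first $k$ epochs. There are at most $N$ such iterations, so $\|A_k^{1/2}(z-x^t)\|^2\le N(2N)^2$. It follows that
\begin{equation}\label{eq:ez}
|\langle e^k,z-x^t\rangle|\le2N^{3/2}\|A_k^{-1/2}e^k\| .
\end{equation}

\subsection{Probability of success}

Let $q$ be the density in \eqref{eq:q}, and draw $z\sim q$ independently of the run. Let $\theta$ be the first $t\le T$ with $z\notin E_t$, and let $\theta=T+1$ if there is no such $t$.

For $t<\theta$ we have $z\in X_{t+1}$, so \eqref{eq:round} gives
\[
\log\frac{p^t(z)}{p^{t+1}(z)}=\tilde\ell^t(z)+\log\int_{E_t}e^{-\tilde\ell^t}p^t\le\ell^t(z)+\log Z_t+\frac c2 .
\]
The event $\{t<\theta\}$ is determined by $z$ and by what precedes the draw of $i_t$. We may therefore apply Lemmas~\ref{lm:mass} and~\ref{lm:loss} on this event and sum over $t\le N$. Writing $k(t)$ for the epoch of iteration $t$, we obtain
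\begin{equation}\label{eq:sum}
\E\left[\log\frac{q(z)}{p^\theta(z)}+\frac c2(\theta-1)+\sum_{t<\theta}\alpha_t(P(x^t)-P^*)\right]\le dK\log2+K+\E[S_1+S_2+S_3],
\end{equation}
where
\begin{align*}
S_1&=\sum_{t<\theta}\alpha_t\left[\tfrac12(f-m^{k(t)-1})(z)-(f-a^t)(z)\right],\\
S_2&=2\sum_{t<\theta}\alpha_t\big(f(z)+b^t(z)-P^*\big)_+,\qquad
S_3=2\sum_{t<\theta}\alpha_t|\langle e^{k(t)-1},z-x^t\rangle| .
\end{align*}

In $S_1$, the positive terms of epoch $k$ add up to at most $W_{k-1}(f-m^{k-1})(z)$. For $k=1$ this is at most $1$. If $k\ge2$ and epoch $k$ contributes at all, then the whole of epoch $k-1$ precedes $\theta$. The negative terms of that epoch add up to exactly $-W_{k-1}(f-m^{k-1})(z)$. Hence $S_1\le1$.

By \eqref{eq:q}, $S_2\le2\cdot2^{K+1}\cdot2^{1-K}=8$.

Epoch $1$ does not contribute to $S_3$. By \eqref{eq:ez}, epoch $k+1$ contributes at most $8W_kN^{3/2}\|A_k^{-1/2}e^k\|$. By \eqref{eq:e}, this has expectation at most $4d$. So $\E S_3\le4dK$, and the right side of \eqref{eq:sum} is at most $15dK$.

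Next we bound the logarithm in \eqref{eq:sum} from below. Consider
\[
R:=\frac{p^\theta(z)}{q(z)}\exp\left(\frac N4\one_{\{\theta\le T\}}\right)\le\frac{p^{T+1}(z)}{q(z)}+e^{N/4}\sum_{t\le T}\one_{\{z\notin E_t\}}\frac{p^t(z)}{q(z)} .
\]
The run is independent of $z$. Integrating over $z$ first and using Lemma~\ref{lm:fit}(iii), we get
\[
\E R\le1+Ne^{N/4}5^de^{1-N/3}\le2 .
\]
By Jensen's inequality $\E\log R\le\log2$. Adding this to \eqref{eq:sum} shows that the nonnegative random variable
\[
U:=\frac N4\one_{\{\theta\le T\}}+\frac c2(\theta-1)+\sum_{t<\theta}\alpha_t(P(x^t)-P^*)
\]
satisfies $\E U\le16dK$.

Suppose that the output has error larger than $\epsilon$. There are three possibilities.
\begin{itemize}
\item If $\theta\le T$, then $U\ge N/4$.
\item If $\theta=T+1$ and the epochs were not completed, then $T=N$ and $U\ge cN/2$.
\item If $\theta=T+1$ and the epochs were completed, then $U\ge W_K(P(w^K)-P^*)\ge2^K\epsilon$.
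\end{itemize}
In each case $U\ge160dK$, by the choice of $K$ and $N$. By Markov's inequality, the failure probability is at most $1/10$.

\subsection{Number of bits}

\paragraph{Sampled nodes.} Since $\|\hat u^t\|_t\le2\sigma_t$, each message consists of $d+1$ integers of absolute value at most $2N^2$. These messages cost $O(Nd\log N)=O(\Lambda d\log\Lambda)$ bits in total.

\paragraph{Polls.} We have $a^t_\tau(x^t)\ge0$, and $a^t_\tau\le1$ on $X$. Lemma~\ref{lm:fit}(i) gives $\|a^t_\tau\|_t\le10$, and Lemma~\ref{lm:fit}(iii) then gives $|a^t_\tau|\le20N$ on $E_t$. Hence $|m^{k-1}_\tau|\le20N$ on $X_t$ for $t\in\cI_k$. Since $(x^t,\Sigma_t)$ fits $p^t$, it follows that $s^t_\tau=O(N)$.

The second argument of Poll is at least $\eta2^{-K}$. So Lemma~\ref{lm:poll}(iii) applies with $\lambda=O(K+\log N)=O(\Lambda)$. The expected cost of all polls is $O(\Lambda n\log(2+\Lambda/n))$.

\paragraph{Ends of epochs.} For a completed epoch $k$ we have $g^k_\tau=\frac1{W_k}\sum_{t\in\cI_k}\alpha_t\nabla u^t_\tau$. Moreover, $A_k^{-1}\preceq\Sigma_t$ for $t\in\cI_k$. Since $\alpha_t\bar s^t\le2\eta\le1$,
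\[
\frac1n\sum_\tau\|A_k^{-1/2}g^k_\tau\|\le\frac1{W_k}\sum_{t\in\cI_k}\alpha_t\bar s^t\le\frac{T_k}{W_k}.
\]
For $k\ge2$ we have $A_k\succeq A_{k-1}$ and $\Delta_{k-1}=2\Delta_k$. So \eqref{eq:e} gives $\|A_k^{-1/2}e^{k-1}_\tau\|\le2\sqrt d\,\Delta_k$. This also holds for $k=1$, since $e^0_\tau=0$.

Rounding moves a coordinate by at most $1$, and $\|\cdot\|_1\le\sqrt d\,\|\cdot\|$. Therefore the $nd$ integers sent after epoch $k$ have mean absolute value at most
\[
3+\frac{T_k}{W_k\sqrt d\,\Delta_k}=3+\frac{T_kN^{3/2}}{d\sqrt n}.
\]
Pad the list of all these integers with zeros to length $ndK$. Because $\sum_kT_k\le N=O(dK)$, its mean absolute value is $O(1+\Lambda^{3/2}/\sqrt n)$. By \eqref{eq:code}, the cost is $O(\Lambda n\log(2+\Lambda^3/n))$.

The three costs add up to the stated bound. Stop the protocol once it has used ten times this bound. By Markov's inequality, it still succeeds with probability at least $4/5$. This proves \eqref{eq:main}.

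\subsection{Running time}

The only step that needs discussion is finding a pair that fits $p^t$. We use the standard guarantee for log-concave sampling \cite{ApK,LV}. Let $Y$ be a convex body with a membership oracle and with known inner and outer balls whose radii have ratio $\varrho$. Let $V$ be a convex function on $Y$ with an evaluation oracle and $\sup V-\inf V\le H$. Then the density proportional to $e^{-V}\one_Y$ can be sampled, within total variation distance $\delta$, in time polynomial in $d$, $\varrho$, $H$ and $1/\delta$.

This applies to $p^1$ by hypothesis. For $p^{t+1}$, Lemma~\ref{lm:fit}(i) gives
\[
E_{x^t,\Sigma_t}(\tfrac1{10})\subseteq X_{t+1}\subseteq E_{x^t,\Sigma_t}(N).
\]
So $\varrho\le10N$ after an affine change of variables. Here $V=\sum_{j\le t}\tilde\ell^j$. By Lemma~\ref{lm:fit}(iii), the norm bounds in the proof of Lemma~\ref{lm:mass}, and \eqref{eq:round}, we have $|\tilde\ell^j|\le N$ on $E_j$. So $H\le2N^2$.

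Take $M$ independent samples from $p^t$, and let $(x^t,\Sigma_t)$ be their empirical mean and covariance. Then $\|u\|_t^2$ is the empirical mean of $u^2$. In coordinates where $p^t$ is isotropic, the matrix $(1,z)(1,z)^\top$ has mean $I$. Its entries have variance $O(1)$ by Lemma~\ref{lm:LV}. Its empirical average therefore has expected squared Frobenius error $O(d^2/M)$. If the Frobenius error is at most $\gamma/2$, the pair fits $p^t$. For a suitable $M=O(d^2N)$, this fails with probability at most $1/(200N)$. Approximate sampling with $\delta=1/(200NM)$ adds at most another $1/(200N)$.

The nodes use shared randomness, so they obtain the same pair without communicating. Couple this run with one in which every pair that fails to fit is replaced by the exact mean and covariance. The analysis above applies to the second run, and the two runs agree with probability at least $99/100$. \qed

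\section{Proofs of Theorem~\ref{th:lower} and Corollary~\ref{co:tight}}

\subsection{Proof of Theorem~\ref{th:lower}}

Let $\beta_1,\dots,\beta_n$ be independent and uniform on $[0,1]^d$, with average $\bar\beta$. Then $P(x)-P^*=\|x-\bar\beta\|^2/d$. Given a protocol with at most $B$ bits, fix its randomness so that it succeeds with probability at least $2/3$ over the inputs.

The resulting deterministic protocol has at most $2^B$ transcripts. The inputs that produce a given transcript form a product set $R=R_1\times\dots\times R_n$, and they share the same output. Write $|\cdot|$ for Lebesgue measure.

Fix a node $j$ and the inputs of all other nodes. On $R$, success confines $\beta_j$ to a ball of radius $n\sqrt{\epsilon d}$. This ball has volume at most $V:=(2\pi e\,n^2\epsilon)^{d/2}$. The successful inputs in $R$ therefore have measure at most $V\prod_{\tau\ne j}|R_\tau|$. Taking the geometric mean over $j$ gives the bound $V|R|^{1-1/n}$.

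Since $\sum_R|R|=1$, H\"older's inequality yields
\[
\frac23\le V\sum_R|R|^{1-1/n}\le V\,2^{B/n}.
\]
Finally, $\frac32V\le(40n^2\epsilon)^{d/2}$, which proves the theorem. \qed

\subsection{Proof of Corollary~\ref{co:tight}}

The condition $\epsilon\le(10n)^{-3}$ gives $40n^2\epsilon\le\epsilon^{1/3}$. So the lower bound follows from Theorem~\ref{th:lower}.

Since $d\le n$, we also have $\Lambda\le2d\log_2(1/\epsilon)$. The bracket in \eqref{eq:main} is $O(n\log\Lambda)$ when $n\ge d$, and it is $O(n)$ when $n\ge\Lambda^3$. This gives both upper bounds. \qed

\end{document}
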